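\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\V}{\mathbb V}
\newcommand{\I}{\mathbb I}
\newcommand{\A}{\mathcal A}
\newcommand{\bR}{\mathbf R}
\newcommand{\bb}{\mathbf b}
\newcommand{\sO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\sU}{\mathscr U}
\newcommand{\sV}{\mathscr V}
\newcommand{\fU}{\mathfrak U}
\newcommand{\p}{\mathfrak p}
\newcommand{\rQ}{\mathrm Q}
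\newcommand{\rS}{\mathrm S}
\newcommand{\sfB}{\mathsf B}
\newcommand{\sfK}{\mathsf K}
\newcommand{\Gr}{\mathcal G\mathfrak r}
\newcommand{\tGr}{\widetilde{\mathcal G\mathfrak r}}
\newcommand{\hT}{\widehat T}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\xs}{\xrightarrow{\ \sim\ }}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title[Center of the hybrid category $\sO$ over an arbitrary ring]
{Center of the category $\sO$ for a hybrid quantum group over an arbitrary ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the center of the category $\sO$ for the hybrid quantum group, over any commutative ring and for any values of the parameters, with a completed equivariant $K$-theory ring of a twisted affine Grassmannian. In particular the center commutes with base change. Over $\C$, this extends Situ's description of the center by the cohomology of a fixed locus to all roots of unity and to non-integral weights. The proof uses a Whittaker functor, whose exactness we deduce from a non-vanishing theorem for singular vectors.
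\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and notations}
%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Main results}
Fix a simply-connected semisimple complex group $G$, with weight lattice $\Lambda$, root lattice $\rQ$ and Langlands dual $\check G$. Gaitsgory's \emph{hybrid quantum group} \cite{Gai} has Lusztig's form as its positive half and a De Concini--Kac form as its negative half. Write $\sO$ for its category $\sO$ over $\C$ at a primitive $l$-th root of unity $\zeta$, and $\Gr$ for the affine Grassmannian of $\check G$. Situ \cite[Thm A]{Situ2} proved that a map of Bezrukavnikov--Boixeda Alvarez--Shan--Vasserot \cite{BBASV} extends to an isomorphism
\begin{equation}\label{eq Situ}
H^\bullet(\Gr^\zeta)^\wedge\xs Z(\sO),
\end{equation}
provided that $l$ is odd, at least the Coxeter number, prime to $|\Lambda/\rQ|$, and prime to $3$ if $G$ has a factor of type $G_2$. A deformed version had been proved in \cite{Situ1}. It does not imply \eqref{eq Situ} formally, because a category can acquire new central elements when it is specialized. We show that for the hybrid quantum group this never happens, whatever the specialization.

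\subsubsection{Center over an arbitrary ring}
Let $\bR=\Z[q^{\pm1}][\kappa_\nu]_{\nu\in\rQ}$ be the group algebra of $\rQ$ over $\Z[q^{\pm1}]$. Each commutative $\bR$-algebra $R$ gives a category $\sO_R$, in which $K_\nu$ acts on the weight space $\mu$ by $\kappa_\nu q^{(\nu,\mu)}$. The category $\sO$ above is the case $R=\C$, $q=\zeta$, $\kappa=1$. Let $\tGr$ be the twisted affine Grassmannian of \textsection\ref{subsect Gr}, which equals $\Gr$ if $G$ is simply laced. It carries an action of a torus $\hT$ that includes the loop rotation, and its fixed points are labelled by $\Lambda$.

\begin{thmx}[Theorem \ref{thm main}]\label{thm A}
For every commutative $\bR$-algebra $R$ there is an isomorphism of $R$-algebras, natural in $R$,
$$\bb_R:\ K_{\hT}(\tGr)^\wedge_R\xs Z(\sO_R).$$
A class acts on the Verma module $M(\lambda)_R$ by its restriction to the fixed point $\lambda$.
\end{thmx}

There is no condition on the order of $q$, on the characteristic, or on $\kappa$, and $R$ need not be reduced or Noetherian. For $R=\C$ we obtain a cohomological statement, together with the exact range in which the ordinary affine Grassmannian gives the answer.

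\begin{thmx}[Theorem \ref{thm C}]\label{thm B}
Let $R=\C$.
\begin{enumerate}
\item For any values of $q$ and $\kappa$, let $s\in\hT$ be the corresponding point. Then $Z(\sO_\C)\simeq H^\bullet(\tGr^{\,s})^\wedge$, and the blocks of $\sO_\C$ correspond to the connected components of $\tGr^{\,s}$.
\item Let $\kappa=1$ and $q=\zeta$, where $\zeta^2$ has finite order $\ell\geq1$. Then the algebras $Z(\sO_\C)$ and $H^\bullet(\Gr^{\zeta^2})^\wedge$ are isomorphic if and only if $\ell$ is prime to the lacing number of every simple factor of $G$.
\end{enumerate}
\end{thmx}

For odd $l$ we have $\Gr^{\zeta^2}=\Gr^\zeta$, so (2) contains \eqref{eq Situ}; see also Remark \ref{rmk Situ}. The blocks over an arbitrary field are given in Corollary \ref{cor blocks}.

\subsubsection{The Whittaker functor}
Our tool is a functor $\V$ of Whittaker coinvariants, defined on the ind-completion $\hO_R$ of $\sO_R$.

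\begin{thmx}[Theorems \ref{thm exact} and \ref{thm main}]\label{thm Wh}
For every $R$, the functor $\V:\hO_R\to R\text{-}\mathrm{Mod}$ is exact and takes Verma modules to free modules of rank one. Its dual $\Hom_R(\V(-),R)$ is represented by an object $\I_R$, and the restriction map $Z(\sO_R)\to\End(\I_R)$ is an isomorphism.
\end{thmx}

The last assertion is an analogue of Soergel's Endomorphismensatz \cite{Soe}.

\subsubsection{Earlier work}
Besides \cite{Situ1,Situ2}, the closest papers are the following. Losev \cite{Los} uses Whittaker coinvariants on the deformed category $\sO$ over $\C$, at odd roots of unity, to compare it with the affine Hecke category. He lists even orders, non-integral weights and positive characteristic as settings still to be treated. L\"owit \cite{Low} describes the complexified equivariant $K$-theory of $\Gr$ and its fibers. He also announces joint work in progress with Hausel, which relates the integral $K$-theory ring to the center of an integral quantum category $\sO$. We have not seen that work. It may well contain the case $R=\bR$ of Theorem \ref{thm A}, for which we claim no priority. The point of the present paper is the passage to an arbitrary $R$, and in particular to an arbitrary field.

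Several of the techniques are borrowed. Constructing central elements by a reduction to codimension one follows \cite{Fie,Situ1}. That Whittaker vectors compute Soergel's functor is due to Backelin \cite{Bac}. The twisted character that we use is Sevostyanov's \cite{Sev}; it is also a case of Feigin's homomorphism, see \cite{IM}. Reflecting singular vectors by complex powers of a Chevalley generator goes back to Malikov--Feigin--Fuchs \cite{MFF}, see also \cite{IM,Mat}. Twisted Grassmannians appear in $K$-theory for the non-simply-laced types in \cite{FT}.

\subsection{Main steps of proof}
The argument in \cite{Situ2} goes block by block, and relies on the quantum Frobenius map, on translation functors and on the Arkhipov--Bezrukavnikov--Ginzburg equivalence. We use none of these, and we treat all blocks at once.

\subsubsection{Singular vectors}
The key statement is that, over any field, a nonzero singular vector of a Verma module pairs non-trivially with a monomial $E_1^{(n_1)}\cdots E_r^{(n_r)}$. To prove it we reflect the vector in a simple root. The result may have a pole, and we show that the order of the pole is small enough for an induction on the height.

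\subsubsection{Exactness}
It follows that $\V$ turns every nonzero map of Verma modules over a field into an isomorphism. From this we deduce that $\V$ is exact, and that $Z(\sO_R)$ embeds into $\End(\I_R)=\Hom_\bR(C,R)$, where $C=\V(\I_\bR)$ does not depend on $R$.

\subsubsection{Base change}
By exactness the $\bR$-module $C$ is flat, so it is determined by its localizations at primes of height one. There we find that $C$ is free on the basis dual to the Schubert classes. This gives Theorem \ref{thm A} for all $R$.

\subsection{Arrangement of the paper}
Section \ref{sect 2} sets up the category $\sO_R$ and constructs $\bb_R$. Section \ref{sect 3} proves the theorem on singular vectors. Section \ref{sect 4} studies $\V$ and $\I_R$. In Section \ref{sect 5} we prove that $\bb_R$ is bijective and specialize to fields.

\subsection{Notations and conventions}
\subsubsection{Root data}
Let $\Phi^+$ be the set of positive roots, $\alpha_1,\dots,\alpha_r$ the simple roots, $W$ the Weyl group, and $\rho$ the half-sum of $\Phi^+$. The invariant form $(-,-)$ is normalized by $(\beta,\beta)=2$ for the short roots of each simple factor. Put $d_\beta=(\beta,\beta)/2$ and $d_i=d_{\alpha_i}$. For $\beta\in\Phi^+$ and $n\in\Z$ set
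$$s_{\beta,n}\bullet\lambda=\lambda-\big(\langle\lambda+\rho,\check\beta\rangle-n\big)\beta .$$
These reflections generate the $\rho$-shifted action of $W_\af=W\ltimes\rQ$ on $\Lambda$. We choose a representative in each coset of $\rQ$ in $\Lambda$, and write $\dot\lambda$ for the representative of $\lambda+\rQ$.

\subsubsection{Rings}
Put $\A=\Z[q^{\pm1}]$, $q_\beta=q^{d_\beta}$ and $q_i=q^{d_i}$. The ring $\bR$ is a Noetherian UFD, with fraction field $\K$. We call
$$\varepsilon_{\beta,n}=1-\kappa_\beta^2q_\beta^{2n}\in\bR$$
the \emph{label} of $s_{\beta,n}$. Unless otherwise stated, $R$ is any commutative $\bR$-algebra. A subscript $R$ denotes base change.

\subsubsection{Affine Grassmannians}\label{subsect Gr}
For a root $\beta$ and $n\in\Z$, write $\beta+nd_\beta\delta$ for the affine function $x\mapsto(x,\beta)-nd_\beta$. These functions form an affine root system with Weyl group $W_\af$, dual to the untwisted affine root system of $\check G$. Let $\mathcal G$ be the associated Kac--Moody group (a product over the simple factors of $G$). Each point $\omega\in\Lambda$ of the closed fundamental alcove defines a parahoric subgroup $\mathcal P_\omega$, and we set $\tGr=\bigsqcup_\omega\mathcal G/\mathcal P_\omega$. The torus $\hT$ with character lattice $\rQ\oplus\Z\delta$ acts on $\tGr$. We label the fixed point $w\mathcal P_\omega$ by $w(\omega)-\rho\in\Lambda$. The ring $\bR$ is an algebra over the representation ring $R(\hT)$ via $e^\nu\mapsto\kappa_\nu^2$, $e^\delta\mapsto q^2$. The same construction with the roots $\check\beta+n\delta$ gives $\Gr$, with its action of $\check T\times\mathbb G_{\mathrm m}$.

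\subsubsection{Conventions}
The center $Z(\mathcal C)$ of a category is the endomorphism ring of its identity functor. By $K_{\hT}$ we mean topological $K^0$, equivariant for the maximal compact subgroup of $\hT$. Cohomology has complex coefficients.

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quantum groups and their representations}\label{sect 2}
%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The hybrid quantum group}
Let $\sU$ be the quantum group over $\Q(q)$ with generators $E_i,F_i,K_\nu$ ($\nu\in\rQ$), in the conventions of \cite{Jan}. Thus $K_i=K_{\alpha_i}$,
$$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,$$
$\rS$ is the antipode, and $T_i$ are the braid operators. Let $\tau:\sU^{\leq}\times\sU^{\geq}\to\Q(q)$ be the Hopf pairing \cite[6.12]{Jan}. It satisfies $\tau(yy',x)=\tau(y\otimes y',\Delta x)$ and $\tau(F_i,E_j)=-\delta_{ij}/(q_i-q_i^{-1})$. Let $U^+$ be the $\A$-algebra generated by the divided powers $E_i^{(n)}$, and put
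$$\fU^-=\{y\in\sU^-\mid\tau(y,U^+)\subset\A\},\qquad U^0=\A[K_\nu]_{\nu\in\rQ}.$$
Since $U^{\geq}=U^0U^+$ is a Hopf algebra over $\A$, so is $\fU^-U^0$ by duality. The Drinfeld double formula \cite[Lem 2.1.3]{Tan} writes a product $xy$, with $x\in\sU^\geq$ and $y\in\sU^\leq$, as a combination of the products $y_{(2)}x_{(2)}$. Its coefficients are obtained by applying $\rS$ and $\tau$ to the remaining components of the coproducts. Hence
$$U=\fU^-\otimes U^0\otimes U^+$$
is a Hopf $\A$-subalgebra of $\sU$. This is the \emph{hybrid quantum group}.

A reduced expression of the longest element of $W$ gives root vectors $E_{\beta_j},F_{\beta_j}$, $1\leq j\leq N$. Put $Y_\beta=(q_\beta-q_\beta^{-1})F_\beta$ and $Y_i=(q_i-q_i^{-1})F_i$. We need three standard facts.
\begin{enumerate}
\item[(P1)] The monomials $E_{\beta_N}^{(a_N)}\cdots E_{\beta_1}^{(a_1)}$ form an $\A$-basis of $U^+$ \cite[Thm 6.7]{Lus90}, \cite[41.1]{Lus93}. Up to units of $\A$, the dual basis of $\fU^-$ consists of the monomials $Y_{\beta_N}^{a_N}\cdots Y_{\beta_1}^{a_1}$ \cite[8.29--8.30]{Jan}.
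\item[(P2)] For $j<j'$, the elements $Y_{\beta_j}$ and $Y_{\beta_{j'}}$ commute up to a power of $q$, modulo monomials in $Y_{\beta_{j+1}},\dots,Y_{\beta_{j'-1}}$ \cite{LS}. By (P1) the coefficients lie in $\A$. So for any field $k$ over $\A$, the algebra $\fU^-_k$ is an iterated Ore extension of $k$, hence a Noetherian domain.
\item[(P3)] The algebra $\sU^-\cap T_i(\sU^-)$ is generated by the iterated $q$-commutators $\ad(F_i)^n(F_j)$, $j\neq i$, where $\ad(F_i)(y)=F_iy-K_i^{-1}yK_iF_i$. If the reduced expression begins with $s_i$, the monomials of (P1) with $a_1=0$ form a basis of it \cite[38.1]{Lus93}.
\end{enumerate}
If $q^{2d}-1$ is invertible in $R$ for all $d\leq\max_i d_i$, then $\fU^-_R$ is the usual De Concini--Kac algebra generated by the $F_i$ \cite[Prop 1.7]{DK}, \cite[\textsection2]{LTV}. This is the case in \cite{Situ1,Situ2}. The additional generators $K_\lambda$, $\lambda\in\Lambda$, used there act on weight spaces by prescribed scalars, so they do not affect the category $\sO$.

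\subsection{Category $\sO$}
Let $U^+_{>n}$ be the sum of the components of $U^+$ of height greater than $n$. An object of $\hO_R$ is a $\Lambda$-graded $U\otimes_\A R$-module $M$ such that $K_\nu$ acts on $M_\mu$ by $\kappa_\nu q^{(\nu,\mu)}$, and every vector is killed by some $U^+_{>n}$. Morphisms preserve the grading. The finitely generated objects form the full subcategory $\sO_R$. Restriction of scalars gives a functor $\hO_R\to\hO_\bR$. A homogeneous vector is \emph{singular} if it is killed by $U^+_{>0}$.

Let $P(\lambda,n)_R$ be the module generated by a vector $1_\lambda$ of weight $\lambda$, subject to $U^+_{>n}1_\lambda=0$. It is isomorphic to $\fU^-\otimes(U^+/U^+_{>n})\otimes R$. The Verma module is $M(\lambda)_R=P(\lambda,0)_R$, and each $P(\lambda,n)_R$ has a finite Verma flag. A vector $m\in M_\lambda$ defines a morphism $g_m:P(\lambda,n)_R\to M$, $1_\lambda\mapsto m$, for large $n$. So every object of $\sO_R$ is a quotient of a module with a Verma flag, and has a finite filtration by quotients of Verma modules.

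\begin{lem}\label{lem restr}
The categories $\hO_R$, $\sO_R$, and the full subcategory of modules with a Verma flag, have the same center.
\end{lem}
\begin{proof}
Let $z$ be central in the last category. Any extension of $z$ must satisfy $zm=g_m(z1_\lambda)$, and we take this as a definition. It is independent of $n$, is $R$-linear in $m$, and commutes with morphisms. It commutes with a homogeneous $u\in U$ because $g_{um}=g_m\circ g_{u1_\lambda}$.
\end{proof}

\subsection{$K$-theory}\label{subsect K}
Enumerate $\Lambda=\{\lambda_1,\lambda_2,\dots\}$ so that the union $X_j$ of the Schubert cells of $\lambda_1,\dots,\lambda_j$ is closed in $\tGr$ for each $j$. Distinct fixed points $\lambda$ and $s_{\beta,n}\bullet\lambda$ are joined by a $\hT$-stable projective line of weight $\pm(\beta+nd_\beta\delta)$. The cell of $\lambda_j$ is a representation of $\hT$, whose weights are those of the lines that join $\lambda_j$ to earlier points; see \cite[\textsection5]{HHH}. By the Thom isomorphism, $K_{\hT}(X_j)\to K_{\hT}(X_{j-1})$ is surjective, and its kernel is free over $R(\hT)$ on the Thom class of this cell. Extend that class to an element $\xi_j\in\varprojlim_{j'}K_{\hT}(X_{j'})$; one may take the Schubert classes of \cite{KK}. We put
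$$\sfK_R=K_{\hT}(\tGr)^\wedge_R:=\varprojlim_j K_{\hT}(X_j)\otimes_{R(\hT)}R=\prod_jR\,\xi_j .$$
Write $z(\lambda)\in R$ for the restriction of $z\in\sfK_R$ to the point $\lambda$. Restriction to the lines gives
\begin{equation}\label{eq GKM}
z(\lambda)\equiv z(s_{\beta,n}\bullet\lambda)\pmod{\varepsilon_{\beta,n}}.
\end{equation}
Moreover $\xi_j(\lambda_{j'})=0$ for $j'<j$. Up to a unit, $\xi_j(\lambda_j)$ is the product of the labels of the reflections that move $\lambda_j$ to an earlier point. The following is the usual GKM description, cf.\ \cite{KK,HHH}.

\begin{lem}\label{lem GKM}
Let $R$ be a UFD in which the labels are nonzero and pairwise coprime. Then $\sfK_R$ is the ring of functions $\Lambda\to R$ that satisfy \eqref{eq GKM}.
\end{lem}
\begin{proof}
The map $\sfK_R\to\Fun(\Lambda,R)$ is injective by triangularity. If a function $z$ satisfies \eqref{eq GKM} and vanishes at $\lambda_1,\dots,\lambda_{j-1}$, then $\xi_j(\lambda_j)$ divides $z(\lambda_j)$. Subtract a multiple of $\xi_j$ and repeat.
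\end{proof}

Consider a binomial $1-\kappa_\nu q^a$ with $\nu\neq0$. It equals $1-x^m$ for a monomial $x$ that is part of a basis of the group of monomials. So it is a product of distinct primes of $\bR$, the cyclotomic polynomials in $x$, and the residue field of each of them contains $\Q(q)$. Two such binomials are coprime unless their exponents $(\nu,a)$ are proportional. In particular, Lemma \ref{lem GKM} applies to $\bR$ and its localizations. Also, a prime of height one contains at most one label, which is then a uniformizer.

\subsection{The map from $K$-theory to the center}
\subsubsection{The Casimir operator}
Let $\{x_b\}$ be a homogeneous basis of $U^+$, with dual basis $\{y_b\}$ of $\fU^-$. The sum $\Omega_0=\sum_b\rS(y_b)x_b$ has its terms in $U$, so it acts on every object of $\hO_R$. By \cite[6.1.1]{Lus93} it satisfies $K_i^{-1}E_i\Omega_0=K_i\Omega_0E_i$ and $\Omega_0F_i=F_iK_i\Omega_0K_i$. Let $\Omega$ act on the weight space $\mu$ as $c_\mu\Omega_0$, where
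$$c_\mu=\kappa^2_{\mu-\dot\mu}\,q^{(\mu+\rho,\mu+\rho)-(\dot\mu+\rho,\dot\mu+\rho)}.$$
Then $\Omega$ commutes with $U$ on the modules $P(\lambda,n)_\bR$, hence on all modules. It acts on $M(\lambda)_R$ by $c_\lambda$, and
\begin{equation}\label{eq ratio}
c_\lambda/c_{\lambda-\nu}=\kappa_\nu^2\,q^{2(\lambda+\rho,\nu)-(\nu,\nu)}\qquad(\nu\in\rQ).
\end{equation}
The $c_\lambda$ in one coset of $\rQ$ are distinct in $\K$. So the Verma modules over $\K$ are simple, and every object of $\hO_\K$ is a direct sum of them.

Let $\p\subset\bR$ be a prime of height one, with residue field $k$. Write $\lambda\sim\mu$ if $\lambda-\mu\in\rQ$ and $c_\lambda-c_\mu\in\p$. Call $\{\lambda,\mu\}$ a \emph{$\p$-edge} if $\mu=s_{\beta,n}\bullet\lambda\neq\lambda$ with $\varepsilon_{\beta,n}\in\p$.

\begin{lem}\label{lem ht1}
\begin{enumerate}
\item A class of $\sim$ has at most two elements. If $\lambda\sim\mu$ and $\lambda\neq\mu$, then $c_\lambda-c_\mu$ is a uniformizer of $\bR_\p$.
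\item For $\mu<\lambda$, we have $\Hom(M(\mu)_k,M(\lambda)_k)\neq0$ if and only if $\{\lambda,\mu\}$ is a $\p$-edge.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose $\lambda\sim\lambda-\nu\sim\lambda-\nu'$ with $\nu,\nu'\neq0$. By \textsection\ref{subsect K} the exponents in \eqref{eq ratio} for $\nu$ and $\nu'$ are proportional. So $\nu'=a\nu$ with $a^2(\nu,\nu)=a(\nu,\nu)$, and $\nu'=\nu$. The second assertion holds because the binomials are square-free.

(2) If $s_{\beta,n}\bullet\lambda=\lambda-m\beta$, then \eqref{eq ratio} for $\nu=m\beta$ equals $(\kappa_\beta^2q_\beta^{2n})^m$. Hence either condition implies $\lambda\sim\mu$, and so $k\supset\Q(q)$. Over such a field, the Shapovalov determinant formula \cite[Prop 1.9]{DK} says that $M(\lambda)_k$ is reducible if and only if there is a $\p$-edge $\{\lambda,\mu'\}$ with $\mu'<\lambda$. On the other hand, $M(\lambda)_k$ is reducible if and only if it has a nonzero singular vector of some weight $\mu''<\lambda$. We have $\mu'\sim\lambda\sim\mu''$, so (1) forces $\mu'=\mu''=\mu$.
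\end{proof}

\subsubsection{Construction of $\bb_R$}
\begin{prop}\label{prop b}
There is a homomorphism of $R$-algebras $\bb_R:\sfK_R\to Z(\sO_R)$ such that $z$ acts on $M(\lambda)_R$ by $z(\lambda)$. It is compatible with restriction of scalars along any $R\to R'$.
\end{prop}
\begin{proof}
Let $z\in\sfK_\bR$, and let $P\in\sO_\bR$ have a Verma flag. Let $z$ act by $z(\lambda)$ on the $M(\lambda)_\K$-isotypic part of $P_\K$. We claim that $z$ preserves $P$. As $P$ is free over $\bR$, it suffices to show that $z$ preserves $P_\p$ for each $\p$ of height one.

The grading and the operator $\Omega$ split $P_\p$ into summands $P'$, each with a Verma flag whose factors lie in a single class of $\sim$. If the class has one element, then $z$ is a scalar on $P'$. Otherwise write it as $\{\lambda,\mu\}$ with $\mu\not>\lambda$. The weight space $P'_\lambda$ generates a submodule that is a sum of copies of $M(\lambda)$, and the quotient is a sum of copies of $M(\mu)$. On $P'_\K$ we have
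$$z=z(\lambda)+\frac{z(\mu)-z(\lambda)}{c_\mu-c_\lambda}\,(\Omega-c_\lambda).$$
If $\{\lambda,\mu\}$ is a $\p$-edge, the fraction lies in $\bR_\p$ by \eqref{eq GKM} and Lemma \ref{lem ht1}(1). If not, consider $\Omega-c_\lambda$ modulo $\p$. It factors through a morphism from a sum of copies of $M(\mu)_k$ to a sum of copies of $M(\lambda)_k$, so it vanishes by Lemma \ref{lem ht1}(2). Then $(\Omega-c_\lambda)P'\subset(c_\mu-c_\lambda)P'$. This proves the claim, and Lemma \ref{lem restr} yields $\bb_\bR$.

Now let $M\in\sO_R$. By restriction of scalars, $\sfK_\bR$ acts naturally on $M$. This action commutes with $R$, whose elements are endomorphisms of $M$ in $\hO_\bR$. The module $M$ is a quotient of some $P\otimes_\bR R$, with the Verma factors of $P$ among $\lambda_1,\dots,\lambda_j$. So the action factors through $K_{\hT}(X_j)\otimes\bR$. It extends $R$-linearly to $K_{\hT}(X_j)\otimes R$, and this defines $\bb_R$.
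\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Singular vectors}\label{sect 3}
%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{A twisted character}
For $\nu=\sum n_i\alpha_i\geq0$, put $E^{(\nu)}=E_1^{(n_1)}\cdots E_r^{(n_r)}$. Define an $\A$-linear map $\psi:\fU^-\to\A$ by
$$\psi(y)=\tau(y,E^{(\nu)}),\qquad y\in\fU^-_{-\nu}.$$
Let $\sfB$ be the bilinear form on $\rQ$ for which $\sfB(\alpha_i,\alpha_j)$ equals $(\alpha_i,\alpha_j)$ if $i>j$, equals $d_i$ if $i=j$, and equals $0$ if $i<j$. Then
$$\Delta(E^{(\nu)})=\sum_{\nu'+\nu''=\nu}q^{\sfB(\nu',\nu'')}E^{(\nu')}K_{\nu''}\otimes E^{(\nu'')}.$$
Therefore $\psi(Y_i)=-1$, and
\begin{equation}\label{eq psi}
\psi(yy')=q^{\sfB(\nu,\nu')}\psi(y)\psi(y')\qquad(y\in\fU^-_{-\nu},\ y'\in\fU^-_{-\nu'}).
\end{equation}
In other words, $y\mapsto\psi(y)X^\nu$ is a homomorphism to the quantum torus with multiplication $X^\nu X^{\nu'}=q^{\sfB(\nu,\nu')}X^{\nu+\nu'}$.

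In this section it is convenient to index Verma modules by characters. For an $\A$-algebra $R$ and a character $\chi:\rQ\to R^\times$, let $M(\chi)=\fU^-_R1_\chi$ be the Verma module with $K_\nu1_\chi=\chi(\nu)1_\chi$. We say that a homogeneous element $x$ is \emph{$\chi$-singular} if $x1_\chi$ is singular.

\begin{thm}\label{thm sing}
Let $k$ be a field over $\A$, and $\chi:\rQ\to k^\times$ a character. If $\theta\in\fU^-_k$ is nonzero and $\chi$-singular, then $\psi(\theta)\neq0$.
\end{thm}

\subsection{Localization at a simple root}
Fix $i$, and abbreviate $\alpha=\alpha_i$, $v=q_i$, and $E,F,K,Y$ for $E_i,F_i,K_i,Y_i$. Quantum binomials are taken in $v$, and $\{x;a\}=xv^a-x^{-1}v^{-a}$. The usual commutation formula for $E^{(b)}F^{(c)}$ reads
\begin{equation}\label{eq Kac}
E^{(b)}Y^c=\sum_{a=0}^{\min(b,c)}\qb ca\,Y^{c-a}\prod_{s=1}^a\{K;2a-b-c-s+1\}\,E^{(b-a)} .
\end{equation}
Let $\ad$ be the adjoint action of $\sU$ on itself for the coproduct $\Delta^\op$. Put $e^{(b)}=\ad(E^{(b)})$ and $f^{(b)}=\ad(F^{(b)})$, so that $e(y)=(Ey-yE)K^{-1}$ and $f(y)=Fy-K^{-1}yKF$. We say that $y$ has \emph{weight} $w$ if $KyK^{-1}=v^wy$. Let $\sV=\sU^-\cap T_i(\sU^-)$ and $V=\sV\cap\fU^-$. By (P1) and (P3), $V$ is free over $\A$ and $\fU^-=\bigoplus_{a\geq0}VY^a$.

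\begin{lem}\label{lem V}
\begin{enumerate}
\item The operators $e^{(b)},f^{(b)}$ preserve $V$, and make it an integrable module for Lusztig's form of quantum $\mathfrak{sl}_2$.
\item Let $k$ be a field over $\A$, and let $0\neq u\in V_k$ have weight $-d\leq0$. Then $e^{(b)}u\neq0$ for some $b\geq d$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $j\neq i$ we have $e(F_j)=0$, and $f$ is nilpotent on $F_j$ by the Serre relations. So the generators in (P3) span a finite-dimensional $\mathfrak{sl}_2$-submodule, and $\sV$ is an integrable submodule. As $U$ is a Hopf algebra, $e^{(b)}V\subset U\cap\sV=V$.

Let $y\in V$ be homogeneous. Then $f^{(b)}y$ is an $\A$-combination of the products $F^{(a)}yF^{(b-a)}$. Take a reduced expression that begins with $s_i$. Deleting this letter and completing on the right gives another reduced expression, and $T_i^{-1}$ sends the monomial basis of $V$ to monomials (P1) for the latter. Hence $T_i^{-1}V=T_i^{-1}\sV\cap\fU^-=T_i^{-1}\sV\cap U$. Since $T_i^{-1}(F)=-EK$, we have $T_i^{-1}(F^{(a)})\in U$. So $T_i^{-1}(f^{(b)}y)\in T_i^{-1}\sV\cap U$, which means $f^{(b)}y\in V$.

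(2) Let $p$ be maximal with $u'=f^{(p)}u\neq0$. Then $u'$ has weight $-(d+2p)$ and is killed by all $f^{(s)}$, $s>0$. Hence $f^{(d+2p)}e^{(d+2p)}u'=u'$, and $e^{(d+2p)}f^{(p)}u\neq0$. This vector is a combination of the vectors $f^{(p-t)}e^{(d+2p-t)}u$ with $0\leq t\leq p$.
\end{proof}

For $y\in V$ of weight $w$ we have $Yy=v^{-w}yY+(v-v^{-1})f(y)$. Induction on $c\geq0$ gives
\begin{equation}\label{eq conj}
Y^cy=\sum_{b\geq0}v^{(c-b)(b-w)}\prod_{s=0}^{b-1}\{v^c;-s\}\ f^{(b)}(y)\,Y^{c-b}.
\end{equation}
By \eqref{eq Kac}, \eqref{eq conj} and their versions with the factors reversed, the powers of $Y$ form an Ore set in $\fU^-$ and in $U$. Put
$$L=\fU^-[Y^{-1}]=\bigoplus_{a\in\Z}VY^a .$$
The localization of $M(\chi)$ is a $U$-module $L_R1_\chi$ that contains $M(\chi)$. So we can speak of $\chi$-singular elements of $L_R$. Since $Y$ maps to a unit of the quantum torus, $\psi$ extends to $L$, and \eqref{eq psi} still holds.

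\subsection{Reflection of singular vectors}
For $z\in R^\times$, define an $R$-linear map $\sigma_z:L_R\to L_R$ by
\begin{equation}\label{eq sigma}
\sigma_z(yY^a)=\sum_{b\geq0}(zv^{-b})^{b-w}\prod_{s=0}^{b-1}\{z;-s\}\ f^{(b)}(y)\,Y^{a-b},
\end{equation}
for $y\in V$ of weight $w$. It preserves degrees. It is injective, because the term $b=0$ is $z^{-w}yY^a$ and the other terms involve lower powers of $Y$. By \eqref{eq conj}, we have $\sigma_z(x)=Y^cxY^{-c}$ when $z=v^c$ with $c\geq0$.

\begin{lem}\label{lem refl}
Let $x\in L_R$ have degree $-\nu$. Put $m=\langle\nu,\check\alpha\rangle$, $z=\chi(\alpha)v$, $\chi'(\mu)=\chi(\mu)z^{-\langle\mu,\check\alpha\rangle}$, and $x'=Y^{-m}\sigma_z(x)$.
\begin{enumerate}
\item We have $\psi(x')\in R^\times\psi(x)$.
\item If $x$ is $\chi$-singular, then $x'$ is $\chi'$-singular.
\end{enumerate}
\end{lem}
\begin{proof}
Define operators on $L_R$ by $E_j^{(b)}x1_\chi=D^{(b)}_{j,\chi}(x)1_\chi$, and let $t$ be the integer $(\sfB(\alpha,\nu)-\sfB(\nu,\alpha))/d_i$. The lemma follows from three identities, valid for all $x$ of degree $-\nu$ and all $b\geq1$:
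\begin{align}
\psi(\sigma_zx)&=z^t\psi(x),\label{eq id0}\\
D^{(b)}_{j,\chi'}(x')&=Y^{-m}\sigma_z\big(D^{(b)}_{j,\chi}x\big)\qquad(j\neq i),\label{eq id1}\\
D^{(b)}_{i,\chi'}(x')&=\sum_{a=0}^{b-1}\qb{b-1}a\prod_{s=0}^{a-1}\{z;-m-s\}\ Y^{-m-a}\sigma_z\big(D^{(b-a)}_{i,\chi}x\big).\label{eq id2}
\end{align}
They are linear in $x$ and compatible with base change, so we may assume $R=\bR$ and $\chi(\mu)=\kappa_\mu$. The module $L_\bR$ is free, and an element of $\bR$ that is divisible by $\kappa_\alpha-v^{c-1}$ for infinitely many $c$ is zero. Hence it suffices to prove the identities when $z=v^c$, with $c\geq\max(m,0)$.

In that case \eqref{eq id0} follows from \eqref{eq psi}. By \eqref{eq Kac}, the vector $Y^c1_\chi$ is singular, and $U^0$ acts on it by $\chi'$. So $1_{\chi'}\mapsto Y^c1_\chi$ defines an isomorphism of $U$-modules $L_R1_{\chi'}\to L_R1_\chi$. It sends $Y^{-a}\sigma_z(y)1_{\chi'}$ to $Y^{c-a}y1_\chi$, for all $y\in L_R$ and $a\in\Z$. Now \eqref{eq id1} says that $E_j^{(b)}$ commutes with $Y^{c-m}$.

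For \eqref{eq id2}, apply the formula \eqref{eq Kac} for $E^{(b)}Y^{c-m}$ to $x1_\chi$. The element $K$ acts on $E^{(b-a)}x1_\chi$ by $v^{c-1-m+2(b-a)}$. So the coefficient of $Y^{c-m-a}E^{(b-a)}x1_\chi$ is
$$\qb{c-m}a\prod_{s=1}^a(v^{b-s}-v^{s-b})=\qb{b-1}a\prod_{s=0}^{a-1}\{v^c;-m-s\},$$
which vanishes for $a=b$. This is \eqref{eq id2}.
\end{proof}

The next lemma bounds the pole of a singular vector, and then removes it.

\begin{lem}\label{lem pole}
Let $k$ be a field over $\A$. Let $x=\sum_{a\geq-n}y_aY^a\in L_k$ be $\chi$-singular of degree $-\nu$, with $y_a\in V_k$, $n\in\Z$ and $y_{-n}\neq0$.
\begin{enumerate}
\item The element $xY^n\in\fU^-_k$ is $\chi''$-singular, where $\chi''(\mu)=\chi(\mu)q^{n(\mu,\alpha)}$.
\item If $n\geq1$, then $n<-\langle\nu,\check\alpha\rangle$.
\end{enumerate}
\end{lem}
\begin{proof}
For degree reasons, $E^{(b)}Y^a1_\chi=\gamma_{a,b}Y^{a-b}1_\chi$ with $\gamma_{a,b}\in k$. We have $\gamma_{a,b}=0$ for $0\leq a<b$, since $M(\chi)$ is a submodule. Multiplication gives a bijection
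$$V_k\otimes\bigoplus_{a\in\Z}kY^a1_\chi\xs L_k1_\chi .$$
By the definition of $\ad$, it intertwines $\Delta^\op(E^{(b)})$ with $E^{(b)}$. The antipode axiom gives
$$E^{(b)}\otimes1=\sum_{a=0}^bv^{a(b-a)}\big(1\otimes\rS(E^{(b-a)}K^a)\big)\,\Delta^\op(E^{(a)}).$$
Apply this to $x1_\chi$. Only the term $a=0$ survives, and $\rS(E^{(b)})$ is a unit times $K^{-b}E^{(b)}$. Comparing coefficients, we obtain
\begin{equation}\label{eq rec}
e^{(b)}y_a\in k^\times\,\gamma_{a+b,b}\,y_{a+b}\qquad(a\in\Z,\ b\geq1).
\end{equation}

(1) Taking $a=-n-b$ in \eqref{eq rec} gives $\gamma_{-n,b}=0$ for all $b\geq1$. So $Y^{-n}1_\chi$ is singular. It generates the submodule $\fU^-_kY^{-n}1_\chi\simeq M(\chi'')$, in which $x1_\chi$ corresponds to $xY^n1_{\chi''}$.

(2) Taking $a=-n$ in \eqref{eq rec} gives $e^{(b)}y_{-n}=0$ for all $b\geq n$. The weight of $y_{-n}$ is $-d$, where $d=\langle\nu,\check\alpha\rangle+2n$. If $n\geq-\langle\nu,\check\alpha\rangle$, then $d\geq n$, which contradicts Lemma \ref{lem V}(2).
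\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sing}]
Let $-\nu$ be the degree of $\theta$. We use induction on the height of $\nu$, for all $\chi$ simultaneously. The case $\nu=0$ is clear. Otherwise $(\nu,\nu)>0$, so $m=\langle\nu,\check\alpha\rangle>0$ for some simple root $\alpha$. By Lemma \ref{lem refl}, the element $\theta'=Y^{-m}\sigma_z(\theta)\in L_k$ is nonzero and $\chi'$-singular. Its degree is $-(\nu-m\alpha)$, and $-\langle\nu-m\alpha,\check\alpha\rangle=m$. By Lemma \ref{lem pole} there is an integer $n<m$ such that $\theta'Y^n$ lies in $\fU^-_k$ and is singular for some character. It has degree $-(\nu-(m-n)\alpha)$, so $\psi(\theta'Y^n)\neq0$ by induction. By \eqref{eq psi} and Lemma \ref{lem refl}(1), $\psi(\theta)\neq0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Whittaker functor}\label{sect 4}
%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Exactness}
Let $\widetilde\fU$ be $\fU^-$ with the product $y*y'=q^{-\sfB(\nu,\nu')}yy'$, for $y,y'$ of degrees $-\nu,-\nu'$. By \eqref{eq psi}, $\psi$ is a character of $\widetilde\fU$. An object $M\in\hO_R$ becomes a $\widetilde\fU$-module by $y*m=q^{\sfB(\nu,\mu-\dot\mu)}ym$, for $m\in M_\mu$. Put
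$$\V(M)=\A_\psi\otimes_{\widetilde\fU}M,\qquad \V_t(M)=\mathrm{Tor}_t^{\widetilde\fU}(\A_\psi,M),$$
and write $\overline m$ for the image of $m$ in $\V(M)$. These functors commute with directed colimits and with restriction of scalars. We have $\V(M\otimes_RN)=\V(M)\otimes_RN$ for any $R$-module $N$. Call $M$ \emph{acyclic} if $\V_t(M)=0$ for all $t>0$.

As a $\widetilde\fU$-module, $M(\lambda)_R$ is $\widetilde\fU\otimes_\A R$. So it is acyclic, $\V(M(\lambda)_R)=R\,\overline{1_\lambda}$, and $\overline{y1_\lambda}$ is a power of $q$ times $\psi(y)\overline{1_\lambda}$ for homogeneous $y$. Theorem \ref{thm sing} therefore has the following consequence.

\begin{corollary}\label{cor iso}
If $R=k$ is a field, then $\V$ takes every nonzero morphism $M(\mu)_k\to M(\lambda)_k$ to an isomorphism.\qed
\end{corollary}

\begin{thm}\label{thm exact}
Every object of $\hO_R$ is acyclic. In particular $\V$ is exact.
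\end{thm}
\begin{proof}
\textit{Step 1. The case of a field $k$.}
By (P2), $\fU^-_k$ is an Ore domain. So nonzero morphisms of Verma modules are injective, and proper quotients of Verma modules are torsion over $\fU^-_k$. Every object is a directed union of modules with finite filtrations by quotients of Verma modules. It therefore suffices to show that $\V_t$ vanishes on torsion objects for all $t\geq0$.

We use induction on $t$, with $\V_{-1}=0$. By the same d\'evissage, it is enough to treat $X=M(\lambda)_k/N$ with $N\neq0$. The submodule $N$ contains a nonzero singular vector, hence a Verma submodule $M(\mu)_k$. By Corollary \ref{cor iso}, all the functors $\V_t$, $t\geq0$, vanish on $X'=M(\lambda)_k/M(\mu)_k$. The kernel $X''$ of $X'\to X$ is torsion. The exact sequence $\V_t(X')\to\V_t(X)\to\V_{t-1}(X'')$ gives $\V_t(X)=0$.

\textit{Step 2. The general case.}
By restriction of scalars we may assume $R=\bR$. Suppose the assertion fails. Choose an ideal $J$ that is maximal among those killing a non-acyclic object, and let $M$ be such an object. If $ab\in J$ with $a,b\notin J$, then $aM$ and $M/aM$ are killed by larger ideals, so $M$ would be acyclic. Hence $J$ is prime. Let $k$ be the fraction field of $\bR/J$, and consider
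$$0\to M'\to M\to M\otimes_\bR k\to M''\to0 .$$
The object $M\otimes_\bR k$ is acyclic by Step 1. The objects $M'$ and $M''$ are torsion over $\bR/J$. They are directed unions of objects killed by ideals larger than $J$, so they are acyclic. Then $M/M'$ is acyclic, and so is $M$. This is a contradiction.
\end{proof}

\subsection{The representing object}
The $R$-module $\V(P(\lambda,n)_R)=(U^+/U^+_{>n})\otimes R$ is free of finite rank. Put
$$\I_R=\bigoplus_{\lambda\in\Lambda}\I_{R,\lambda},\qquad \I_{R,\lambda}=\varinjlim_n\Hom_R\big(\V(P(\lambda,n)_R),R\big).$$
Each $\I_{R,\lambda}$ is isomorphic to the graded dual of $U^+_R$. So $\I_R$ is free over $R$, and $\I_R=\I_\bR\otimes_\bR R$. An element $u\in U$ of degree $\nu$ defines morphisms $g_{u1_\lambda}:P(\lambda+\nu,n')_R\to P(\lambda,n)_R$ for $n'\gg n$. Their transposes give a map $u:\I_{R,\lambda}\to\I_{R,\lambda+\nu}$; explicitly,
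$$(u\phi)(\overline{u'1_{\lambda+\nu}})=\phi(\overline{u'u1_\lambda}).$$
This makes $\I_R$ an object of $\hO_R$, since $U^+_{>n}$ kills the $n$-th term of each colimit. The evaluation maps $\phi\mapsto\phi(\overline{1_\lambda})$ send $y*\phi$ to $\psi(y)\phi(\overline{1_\lambda})$. So they induce $\ev:\V(\I_R)\to R$. For $M\in\hO_R$ the map
\begin{equation}\label{eq adj}
\Hom(M,\I_R)\to\Hom_R(\V(M),R),\qquad g\mapsto\ev\circ\V(g),
\end{equation}
is bijective. Its inverse sends a functional $\varphi$ to the morphism $m\mapsto\varphi\circ\V(g_m)$. Let $\iota_\lambda:M(\lambda)_R\to\I_R$ be the morphism that corresponds to the functional $\overline{1_\lambda}\mapsto1$.

\begin{prop}\label{prop inj}
The restriction map $Z(\sO_R)\to\End(\I_R)$ is injective.
\end{prop}
\begin{proof}
We first show that $\iota_\lambda$ is injective. Over a field, a nonzero kernel would contain a nonzero singular vector $\theta1_\lambda$. Then \eqref{eq adj} would give $\psi(\theta)=0$, contrary to Theorem \ref{thm sing}. Over $\bR$, the restriction of $\iota_\lambda$ to a weight space maps a free module of finite rank into a direct summand of $\I_\bR$ that is free of finite rank. This map is injective over every residue field, so it is split injective. Hence it remains injective over any $R$.

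If $P\in\sO_R$ has a Verma flag, then $\V(P)$ is free of finite rank, and \eqref{eq adj} gives a natural morphism $P\to\I_R\otimes_R\V(P)$. Both sides are exact in $P$, so it is injective by induction on the length of the flag. A central element that vanishes on $\I_R$ thus vanishes on all such $P$, and is zero by Lemma \ref{lem restr}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Center of the category $\sO$}\label{sect 5}
%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The module $C$}
Put $C=\V(\I_\bR)$. By \eqref{eq adj} we have
\begin{equation}\label{eq End}
\End(\I_R)=\Hom_\bR(C,R)\qquad\text{for every }R.
\end{equation}
For an $\bR$-module $N$ we have $C\otimes_\bR N=\V(\I_\bR\otimes_\bR N)$. This is exact in $N$ by Theorem \ref{thm exact}, so \emph{$C$ is flat}. Tensoring the exact sequence $0\to\bR\to\K\to\bigoplus_\p\K/\bR_\p$ with $C$ gives
\begin{equation}\label{eq inter}
C=\bigcap_\p C_\p\subset C_\K,
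\end{equation}
where $\p$ runs over the primes of height one.

Let $[\lambda]\in C$ be the class of $\iota_\lambda(1_\lambda)$. The object $\I_\K$ is a direct sum of Verma modules, and each of them occurs once by \eqref{eq adj}. So the $[\lambda]$ form a basis of $C_\K$. For $c\in C$ and $z\in\sfK_\bR$ put
$$\langle c,z\rangle=\ev\big(\V(\bb_\bR(z))\,c\big)\in\bR .$$
We have $\langle[\lambda],z\rangle=z(\lambda)$, and we use this formula to extend the pairing to $C_\K\times\Fun(\Lambda,\K)$.

\begin{prop}\label{prop C}
The map $c\mapsto(\langle c,\xi_j\rangle)_j$ is an isomorphism $C\xs\bigoplus_j\bR$.
\end{prop}
\begin{proof}
The matrix $(\xi_j(\lambda_{j'}))$ is triangular with nonzero diagonal entries, so the same formula gives an isomorphism $C_\K\xs\bigoplus_j\K$. By \eqref{eq inter} it remains to prove the following: if $c=\sum_\lambda a_\lambda[\lambda]\in C_\K$ has $\langle c,\xi_j\rangle\in\bR$ for all $j$, then $c\in C_\p$ for every $\p$ of height one.

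By Lemma \ref{lem GKM} for $\bR_\p$, we have $\langle c,z\rangle\in\bR_\p$ for every function $z:\Lambda\to\bR_\p$ that satisfies \eqref{eq GKM}. As $\p$ contains at most one label, the $\p$-edges are pairwise disjoint. Let $\mathbf 1_\lambda$ be the characteristic function of $\lambda$. If $\lambda$ lies on no $\p$-edge, then taking $z=\mathbf 1_\lambda$ gives $a_\lambda\in\bR_\p$.

Now let $\{\lambda,\mu\}$ be a $\p$-edge, with $\mu<\lambda$ and label $\varepsilon$. Taking $z=\mathbf 1_\lambda+\mathbf 1_\mu$ and $z=\varepsilon\mathbf 1_\lambda$ gives $a_\lambda+a_\mu\in\bR_\p$ and $\varepsilon a_\lambda\in\bR_\p$. Let $k=\bR_\p/(\varepsilon)$. By Lemma \ref{lem ht1}(2) there is a nonzero morphism $g:M(\mu)_k\to M(\lambda)_k$. By Corollary \ref{cor iso} we can rescale it so that $\V(g)$ sends $\overline{1_\mu}$ to $\overline{1_\lambda}$. Then $\iota_\lambda\circ g=\iota_\mu$ by \eqref{eq adj}, and so $[\lambda]=[\mu]$ in $C\otimes_\bR k$. That is, $[\lambda]-[\mu]\in\varepsilon C_\p$. Hence
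\[
a_\lambda[\lambda]+a_\mu[\mu]=(a_\lambda+a_\mu)[\mu]+a_\lambda([\lambda]-[\mu])\in C_\p .\qedhere
\]
\end{proof}

\subsection{The main theorem}
\begin{thm}\label{thm main}
For every commutative $\bR$-algebra $R$, both maps
$$K_{\hT}(\tGr)^\wedge_R\xrightarrow{\ \bb_R\ }Z(\sO_R)\longrightarrow\End(\I_R)$$
are isomorphisms.
\end{thm}
\begin{proof}
Under \eqref{eq End}, the composition sends $\sum_jr_j\xi_j$ to the functional $c\mapsto\sum_jr_j\langle c,\xi_j\rangle$. By Proposition \ref{prop C} it is bijective. The second map is injective by Proposition \ref{prop inj}, so both maps are bijective.
\end{proof}

\begin{corollary}\label{cor bc}
If $J\subset R$ is a finitely generated ideal, then the natural map $Z(\sO_R)/JZ(\sO_R)\to Z(\sO_{R/J})$ is an isomorphism.
\end{corollary}
\begin{proof}
We have $J\cdot\prod_jR\,\xi_j=\prod_jJ\,\xi_j$.
\end{proof}

\begin{rmk}\label{rmk Situ}
The map \eqref{eq Situ} is the reduction, modulo the maximal ideal, of the isomorphism of \cite[Thm A]{Situ1} over a power series ring. So Corollary \ref{cor bc} gives a new proof that this particular map is bijective.
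\end{rmk}

\subsection{Specialization to fields}
For a field $k$ over $\bR$, let $W_k\subset W_\af$ be the subgroup generated by the reflections whose labels vanish in $k$.

\begin{corollary}\label{cor blocks}
The indecomposable blocks of $\sO_k$ are indexed by the $(W_k,\bullet)$-orbits in $\Lambda$. The module $M(\lambda)_k$ lies in the block of $W_k\bullet\lambda$.
\end{corollary}
\begin{proof}
Let $R$ be the localization of $\bR$ at the kernel of $\bR\to k$. The characteristic function of an orbit satisfies \eqref{eq GKM} over $R$. By Lemma \ref{lem GKM} it defines an idempotent of $\sfK_R$, hence of $Z(\sO_k)$. Conversely, by Theorem \ref{thm main} and \eqref{eq GKM}, any element of $Z(\sO_k)$ acts on the Verma modules by scalars that are constant on orbits. A central idempotent that kills all Verma modules kills all modules with a Verma flag, so it is zero. Hence the idempotents above are primitive.
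\end{proof}

Now let $k=\C$. The homomorphism $R(\hT)\to\bR\to\C$ is evaluation at a point $s\in\hT$. Put $H^\bullet(\tGr^{\,s})^\wedge=\varprojlim_jH^\bullet(X_j^s)$, and define the completion for $\Gr$ in the same way. This is the completion by formal sums of Schubert classes used in \cite{Situ2}.

\begin{thm}\label{thm C}
\begin{enumerate}
\item There is an isomorphism $H^\bullet(\tGr^{\,s})^\wedge\xs Z(\sO_\C)$, under which a class acts on $M(\lambda)_\C$ by its restriction to the point $\lambda$. In particular, blocks correspond to connected components of $\tGr^{\,s}$.
\item Let $\kappa=1$ and $q=\zeta$, where $\zeta^2$ has order $\ell$. If $\ell$ is prime to all $d_\beta$, then $(1)$ also holds with $\Gr^{\zeta^2}$ in place of $\tGr^{\,s}$. Otherwise the algebras $H^\bullet(\Gr^{\zeta^2})^\wedge$ and $Z(\sO_\C)$ are not isomorphic.
\end{enumerate}
\end{thm}
\begin{proof}
(1) We need the standard identification of $\sfK_\C$ with $H^\bullet(\tGr^{\,s})^\wedge$, cf.\ \cite{Seg,Low}, and we recall its proof. Restrict an equivariant bundle to $X_j^s$, decompose it into eigenbundles $\mathcal E_a$ for $s$, and form $\sum_aa\,\mathrm{ch}(\mathcal E_a)$. This defines a ring homomorphism $K_{\hT}(X_j)\otimes_{R(\hT)}\C\to H^\bullet(X_j^s)$. The space $X_j^s$ is paved by the $s$-fixed subspaces of the cells. The Thom class of a cell maps to the Thom class of its fixed subspace, multiplied by a product of nonzero numbers $1-e^\gamma(s)$. So the homomorphism is bijective, by induction on $j$. Pass to the limit and apply Theorem \ref{thm main}.

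(2) Let $R$ be the completion at the origin of the polynomial ring $\mathrm{Sym}(\rQ\otimes\C)[\hbar]$, with $q=\zeta\exp(\hbar)$ and $\kappa_\nu=\exp(\nu)$. Let $\sfK'_R$ be the analogue of $\sfK_R$ for $\Gr$, formed via $e^{\check\beta}\mapsto\exp(2\beta/d_\beta)$ and $e^\delta\mapsto q^2$. The labels of $s_{\beta,n}$ for $\tGr$ and for $\Gr$ are respectively
$$1-\zeta^{2nd_\beta}\exp\big(2(\beta+nd_\beta\hbar)\big)\quad\text{and}\quad 1-\zeta^{2n}\exp\big(2(\beta+nd_\beta\hbar)/d_\beta\big).$$
The first is an associate of $\beta+nd_\beta\hbar$ if $\ell\mid nd_\beta$, and is a unit otherwise. The same holds for the second, with the condition $\ell\mid n$. Lemma \ref{lem GKM}, with the same proof for $\Gr$, describes both $\sfK_R$ and $\sfK'_R$ as subrings of $\Fun(\Lambda,R)$. Their reductions modulo the maximal ideal of $R$ are $Z(\sO_\C)$ and, as in (1), $H^\bullet(\Gr^{\zeta^2})^\wedge$. If $\ell$ is prime to all $d_\beta$, the two subrings coincide. This proves the first assertion.

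Otherwise, put $\ell_\beta=\ell/\gcd(\ell,d_\beta)$. The lattice $\rQ'=\sum_\beta\Z\ell_\beta\beta$ strictly contains $\ell\rQ$, and $W_\C=W\ltimes\rQ'$. This group has finitely many orbits in $\Lambda$. It has strictly fewer than $W\ltimes\ell\rQ$, as one sees from the orbit of $-\rho$. By Corollary \ref{cor blocks}, the orbits of $W_\C$ index the primitive idempotents of $Z(\sO_\C)$. But the characteristic functions of the orbits of $W\ltimes\ell\rQ$ lie in $\sfK'_R$, and give nonzero orthogonal idempotents in $H^\bullet(\Gr^{\zeta^2})^\wedge$. So the two algebras are not isomorphic.
\end{proof}

\end{document}
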